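# Validity of the Davey–Stewartson approximation for three-dimensional gravity water waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Davey–Stewartson system describes wave packets of the full three-dimensional gravity water wave problem over a flat bottom, on the time scale $\varepsilon^{-2}$ on which the envelope evolves. The result holds for every carrier wave number, for envelopes of any size, on any compact interval of existence of the envelope, and for unprepared data. The error has the optimal order, and the induced mean flow is justified as well.

## 1. Introduction

Normalize gravity and depth to $1$. The surface elevation $\eta(t,x)$ and surface potential $\psi(t,x)$, $x\in\mathbb R^2$, satisfy
$$\partial_t\eta=G(\eta)\psi,\qquad \partial_t\psi=-\eta-\tfrac12|\nabla\psi|^2+\tfrac12(1+|\nabla\eta|^2)B^2. \tag{1}$$
Here $G(\eta)$ is the Dirichlet–Neumann operator and
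$$B=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta .$$
Put $D=-i\nabla$, $\omega(\xi)=\sqrt{|\xi|\tanh|\xi|}$ and $\Lambda=\omega(D)$. Our unknown is $u=\eta+i\Lambda\psi$.

Fix $k\in\mathbb R^2\setminus\{0\}$. Let $\kappa=|k|$, $\sigma=\tanh\kappa$, $\omega_0=\omega(k)$ and $c=\nabla\omega(k)$, so that $|c|<1$. Define
$$\lambda=\frac{\kappa^2(1-\sigma^2)}{2\omega_0},\qquad \nu=\omega_0\kappa^2\,\frac{9-10\sigma^2+9\sigma^4}{16\sigma^4},$$
$$\Omega=|D|-c\cdot D,\qquad \ell(\mu)=\operatorname{Re}\Big[\Big(\lambda+\frac{k\cdot D}{|D|}\Big)\mu\Big].$$
The Davey–Stewartson (DS) system for an envelope $A(\tau,X)$ and its mean flow $\mu_0$ is
$$i\partial_\tau A+\tfrac12\nabla\cdot(\omega''(k)\nabla A)=\big(\nu|A|^2+\ell(\mu_0)\big)A,\qquad \mu_0=-\frac{\lambda|D|+k\cdot D}{2\omega_0\,\Omega}|A|^2. \tag{2}$$
Eliminating $\mu_0$ gives the familiar nonlocal term
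$$\ell(\mu_0)=-\frac1{2\omega_0}\Big(\lambda^2+\frac{((k+\lambda c)\cdot D)^2}{|D|^2-(c\cdot D)^2}\Big)|A|^2 .$$

For a function $\rho(X,\theta)$ on $\mathbb R^2\times\mathbb T$, let $\rho^{\rm av}$ denote its mean in $\theta$.

**Theorem.** *For every $s\in\mathbb N$ there is $s'$ such that, for all $k\ne0$ and $T_0,M>0$, there are $\varepsilon_0,\delta_0,C>0$ with the following property. Let $A\in C([0,T_0];H^\infty)$ solve (2), and let $\rho,\rho_1\in H^\infty(\mathbb R^2\times\mathbb T;\mathbb C)$ satisfy*
$$\sup_\tau\|A(\tau)\|_{H^{s'}}+\|\rho\|_{H^{s'}}+\|\rho^{\rm av}\|_{L^1}\le M,\qquad \rho_1^{\rm av}=0,\qquad \delta:=\|\rho_1\|_{H^{s'}}\le\delta_0 .$$
*For $0<\varepsilon\le\varepsilon_0$, the solution of (1) with*
$$u(0,x)=\varepsilon A(0,\varepsilon x)e^{ik\cdot x}+(\varepsilon\rho_1+\varepsilon^2\rho)(\varepsilon x,k\cdot x) \tag{3}$$
*exists and is smooth on $[0,T_0/\varepsilon^2]$. On this interval, with $\tau=\varepsilon^2t$ and $X=\varepsilon(x-ct)$, the error $e=u-\varepsilon A(\tau,X)e^{i(k\cdot x-\omega_0t)}$ satisfies*
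$$\|e\|_{H^s}+\varepsilon^{-1}\|e\|_{W^{s,\infty}}\le C(\varepsilon+\delta). \tag{4}$$
*Moreover, with the free long wave $\mu_f(\tau)=e^{-i\tau\Omega/\varepsilon}(\rho^{\rm av}-\mu_0(0))$,*
$$\big\|1_{|D|\le\kappa/2}\,u-\varepsilon^2(\mu_0+\mu_f)(\tau,X)\big\|_{L^\infty}\le C\varepsilon^2(\varepsilon+\delta). \tag{5}$$

The bare wave packet $\rho=\rho_1=0$ is allowed. For $\delta=0$ the uniform error is $O(\varepsilon^2)$. This is optimal, since it is the size of the mean flow in (5). The term $\rho_1$ shows stability under small perturbations of the same order in $\varepsilon$ as the packet. Without the $L^1$ hypothesis, (4) holds with $\varepsilon|\log\varepsilon|^{1/2}+\delta$ in place of $\varepsilon+\delta$.

### Previous results

System (2) was derived formally by Benney–Roskes [2] and Davey–Stewartson [5]. The rigorous results are as follows.

* **Three dimensions, finite depth.** Craig–Schanz–Sulem [4] proved consistency, that is, smallness of the residual; see also [14, Ch. 8]. Error estimates for modulated waves are known for times $O(\varepsilon^{-1})$ [1, 9]. On that time scale the envelope is only translated, to leading order.
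* **Two dimensions.** The nonlinear Schrödinger approximation is justified for times $O(\varepsilon^{-2})$ by Totz–Wu [18] and Ifrim–Tataru [11] in infinite depth, and by Düll–Schneider–Wayne [7] and Düll [6] in finite depth.
* **Three dimensions, infinite depth.** Totz [17] justified the hyperbolic Schrödinger equation for data close to a high-order ansatz. No mean flow enters the limit equation there.
* **Other systems.** Colin–Lannes [3] justified DS, with a free long-wave correction, for a class of quadratic hyperbolic systems.

Wang's global existence theorem [20] concerns small localized data. It does not cover (3), whose $L^2$ norm is of order one. I have not seen the text of the very recent preprint [8] on large-time existence and cannot compare with it. With that reservation, the Theorem is, to my knowledge, the first justification of DS for water waves on its own time scale, even for prepared data.

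### Method

The starting point is Texier's derivation of the Zakharov equations from Euler–Maxwell [16]. There, long and short waves resonate, and the coupling is transparent (it vanishes at the resonance) in one direction only. Texier rescales the long waves by a frequency-dependent factor of size up to $\varepsilon^{-1}$. This moves the singularity to the transparent side, where a triangular normal form of size one removes it.

Water waves of finite depth have the same structure at zero frequency. We use it to prove a linear estimate without loss of derivatives (Proposition 4). The estimate is valid around any nearly free wave field. It therefore applies around the exact solution, which is why neither prepared data nor a high-order expansion is needed.

Similar weights appear in [15, 7]. We also use Alinhac's good unknown as in [13], modified energies as in [10, 6], and an auxiliary phase variable as in [12].

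### Results used without proof

We use three standard facts.

1. The shape derivative formula [13, 14]: $d_\eta(G(\eta)\psi)\,\zeta=-G(\eta)(B\zeta)-\operatorname{div}(V\zeta)$.
2. The first three Taylor terms of $G$ [4], recalled in Section 5.
3. The local theory ([19, Theorem 1.1]; see also [13, 14]). Data $u(0)\in H^\infty$ that are small in $W^{5,\infty}$ generate a unique $H^\infty$ solution. It continues as long as it stays small in $W^{5,\infty}$, and it depends smoothly on parameters in the data.

## 2. Structure of the equations

We identify $u$ with the real vector $(u_1,u_2)=(\eta,\Lambda\psi)$. Then $-i\Lambda$ becomes $L=J\Lambda$, where $J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$.

Write $\|\cdot\|$ for the $L^2$ norm, $(\cdot,\cdot)$ for the real part of the $L^2$ product, and $\langle\xi\rangle=1+|\xi|$. The rescaling of long waves is
$$\vartheta(\xi)=\min(1,\varepsilon+|\xi|),\qquad \|z\|_*=\|\vartheta(D)^{-1}z\|.$$
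Since $\omega(\xi)\le\min(|\xi|,|\xi|^{1/2})$, we have, uniformly in $\varepsilon$,
$$\|z\|\le\|z\|_*\le\varepsilon^{-1}\|z\|,\qquad \|\Lambda z\|_*\lesssim\|z\|_{H^{1/2}}. \tag{6}$$

### An elementary calculus

For $h=\int\hat h(p)e^{ip\cdot x}dp$, put $\|h\|_{\mathcal A^r}=\int\langle p\rangle^r|\hat h|\,dp$. For $r\ge0$ this is a Banach algebra norm. For a matrix symbol $b$, put
$$|b|_m=\sup_\xi\langle\xi\rangle^{-m}|b(\xi)|+\sup_{\xi,\ |q|\le1}\langle\xi\rangle^{1-m}|b(\xi+q)-b(\xi)|.$$
On bounded sets this requires only boundedness, not continuity.

An operator has *order $m$* if it has the form
$$P=b_0(D)+\int e^{ip\cdot x}b(p,D)\,dp,\qquad |b_0|_m+\int\langle p\rangle^r|b(p,\cdot)|_m\,dp<\infty .$$
We write $P=O_m(a)$ if this norm is $\lesssim a$. The identity
$$e^{ip\cdot x}b(D)\,e^{ip'\cdot x}b'(D)=e^{i(p+p')\cdot x}b(D+p')b'(D)$$
and Peetre's inequality give the following rules.

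* An operator of order $m$ maps $H^s$ to $H^{s-m}$ and $\mathcal A^s$ to $\mathcal A^{s-m}$, if $r\ge|s-m|$.
* Under composition, orders add and bounds multiply.
* If $P=O_m(a)$ and $P'=O_{m'}(a')$ have commuting symbols and $m+m'\le1$, then $\|[P,P']\|_{L^2\to L^2}\lesssim aa'$.

The operators $\Lambda$, $\nabla\Lambda^{-1}$ and $\vartheta^{-1}\Lambda$ have order $\frac12$. Also $|\omega(\cdot+p)-\omega|_{-1/2}\lesssim\langle p\rangle^2$, so the commutator of $\Lambda$ with a function has order $-\frac12$.

Each rule costs a bounded number of powers of $\langle p\rangle$, and we use only bounded orders. We therefore fix a sufficiently large absolute integer $r_0$, measure coefficient functions in $\mathcal A=\mathcal A^{r_0}$, and suppress $r$. The integer $r_0$ does not depend on the number of derivatives estimated later.

A matrix of $2\times2$ blocks has *type $m$* if, in each block, the diagonal entries have order $m$ and the off-diagonal entries have order $m-\frac12$.

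**Lemma 1.** *For each $r$, the self-adjoint operator $g(\eta)=\Lambda^{-1}G(\eta)\Lambda^{-1}$ is a convergent power series in small $\eta\in\mathcal A^{r+2}$, with values in the operators of order $0$. Also $g(0)=1$.*

*Proof.* Write the vertical coordinate as $y+(1+y)\eta(x)$, $-1<y<0$. The Dirichlet form becomes $\int(1+\mathsf P)\nabla_{x,y}\phi\cdot\nabla_{x,y}\phi$, where
$$\mathsf P=\begin{pmatrix}\eta I&-(1+y)\nabla\eta\\-(1+y)\nabla\eta^T&\dfrac{(1+y)^2|\nabla\eta|^2-\eta}{1+\eta}\end{pmatrix}.$$
In $L^2((-1,0);\mathbb C^3)$, let $\Pi(\xi)$ be the orthogonal projection onto $\{(i\xi f,f'):f\in H^1,\ f(0)=0\}$. Let
$$E(\xi)=\frac{\big(i\xi\cosh((1+y)|\xi|),\ |\xi|\sinh((1+y)|\xi|)\big)}{\omega(\xi)\cosh|\xi|}.$$
This is a unit vector, and $\Pi E=0$.

The potential is characterized by $\nabla\phi-E(D)\Lambda\psi\in\operatorname{Ran}\Pi(D)$ and $\Pi(D)(1+\mathsf P)\nabla\phi=0$. Hence $\nabla\phi=(1+\Pi\mathsf P)^{-1}E\Lambda\psi$, and
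$$g=E^*(1+\mathsf P)(1+\Pi\mathsf P)^{-1}E=1+\sum_{j\ge1}E^*\mathsf P(-\Pi\mathsf P)^{j-1}E .$$

Direct differentiation gives $\|\nabla_\xi E\|\lesssim|\xi|^{-1}$ for $|\xi|\ge1$. A unit vector $(i\xi f,f')$ has $\|f\|\le|\xi|^{-1}$, so
$$\|\Pi(\xi+q)-\Pi(\xi)\|\le\frac{|q|}{|\xi|}+\frac{|q|}{|\xi+q|}.$$
Thus $|E|_0$ and $|\Pi|_0$ are finite. By telescoping, the $j$-th term of the series has norm at most
$$C(j+1)\Big(\int\langle p\rangle^{r+1}\|\hat{\mathsf P}(p)\|_{L^\infty_y}\,dp\Big)^j.$$
Finally, $\mathsf P$ is analytic in $\eta$ for the norm in parentheses, and vanishes at $\eta=0$. ∎

Consequently $B$ and $V$ are analytic in $u$. Equation (1) reads $\partial_tu=F(u)$, where $F(u)-Lu$ is $\Lambda$ applied to a power series that vanishes to second order. These maps are analytic near $0$ between spaces $\mathcal A^r$, with a fixed loss in $r$. The left factor $\Lambda$ is the transparency.

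Define the good unknown $\mathcal G(u)z=(z_1,\ z_2-\Lambda(Bz_1))$.

**Lemma 2.** *For $u$ small in $\mathcal A$, we have $dF(u)=\mathcal G^{-1}\mathcal M_0\mathcal G$, where*
$$\mathcal M_0=\Lambda\begin{pmatrix}-\Lambda^{-1}\operatorname{div}(V\,\cdot)&g\\-(1+V\cdot\nabla B)&-V\cdot\nabla\Lambda^{-1}\end{pmatrix}.$$
*For $j\ge1$,*
$$\mathcal G\,d^{j+1}F(u)(h_1,\dots,h_j,\cdot)\,\mathcal G^{-1}=\Lambda H_j(u;h_1,\dots,h_j),\qquad H_j=O_1\Big(\prod\|h_i\|_{\mathcal A}\Big).$$
*The operator $H_1(u;h)$ is analytic in $u$ with values in type $\frac12$. If $v$ is also small in $\mathcal A$, then*
$$\|\mathcal G(v)\,d^{j+1}F(u)(h_1,\dots,h_j,z)\|_*\lesssim\|z\|_{H^2}\prod\|h_i\|_{\mathcal A}. \tag{7}$$

*Proof.* Let $(\zeta,\dot\psi)$ be a variation, and put $\phi=\dot\psi-B\zeta$. The variation of the first right-hand side in (1) is $I=G\phi-\operatorname{div}(V\zeta)$. The variation of the second is
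$$-\zeta-V\cdot\nabla\dot\psi+BI+BV\cdot\nabla\zeta=BI-(1+V\cdot\nabla B)\zeta-V\cdot\nabla\phi .$$
This proves the formula for $dF$.

Consider the operators $\Lambda P$ where the entries of $P$ have orders $\begin{pmatrix}1/2&0\\1&1/2\end{pmatrix}$. This class contains $\mathcal M_0$, and it is stable under left and right multiplication by $\mathcal G^{\pm1}$. So $dF$ is analytic with values in this class. Cauchy's estimates give the bound on $H_j$, and (6) then gives (7).

Finally, differentiate the formula for $dF$. With $\dot B=dB(u)h$,
$$\Lambda H_1=d\mathcal M_0(u)h-\Lambda\begin{pmatrix}g\Lambda\dot B&0\\ \dot B\operatorname{div}V-(V\cdot\nabla\dot B)&-\dot B\Lambda g\end{pmatrix}.$$
The lower left entry of the last matrix is multiplication by a function. So $H_1$ has type $\frac12$. ∎

## 3. The linear estimate

Put $c_0=\kappa/2$. A function $h(t)$ is *nearly free* if there is $h^\flat(t)$, with Fourier support in $\{|p|\ge c_0\}$, such that
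$$\|h^\flat\|_{\mathcal A}\lesssim\varepsilon,\qquad\|h-h^\flat\|_{\mathcal A}\lesssim\varepsilon^2,\qquad\|(\partial_t-L)h^\flat\|_{\mathcal A}\lesssim\varepsilon^3 .$$
It is *admissible* if in addition $\|\partial_t^jh-L^jh\|_{\mathcal A}\lesssim\varepsilon^2$ for $j=1,2$. In this section, constants depend on those in these definitions, and $\varepsilon$ is small in terms of them.

For $\iota=\pm1$, put $h_\iota=h^\flat_1+i\iota h_2^\flat$. Then $(\partial_t+i\iota\Lambda)h_\iota=O(\varepsilon^3)$. An *oscillatory operator* of order $m$ is a finite sum of terms
$$\int\hat h_\iota(t,p)\,e^{ip\cdot x}b(p,D)\,dp, \tag{8}$$
where $h$ is nearly free, $b$ is independent of $t$, and $|b(p,\cdot)|_m$ is bounded by a fixed power of $\langle p\rangle$. Such an operator is $O_m(\varepsilon)$.

Each operator-valued series of Section 2, evaluated at nearly free functions, is the sum of its constant term, an oscillatory operator and $O_m(\varepsilon^2)$. To see this, keep its linear term and replace $h$ by $h^\flat$.

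Define $\mathcal DN=\partial_tN+[N,L]$, so that
$$(\partial_t-L)(NW)=(\mathcal DN)W+N(\partial_t-L)W .$$
Let $\chi=1_{|D|\le c_0/2}$.

**Lemma 3.** *Let $Q$ be oscillatory of type $0$, and let $P_1$ be oscillatory of order $\frac12$. There are operators $N_0,N_1,N_2$ with the following properties.*

*(a) $\mathcal DN_0=\vartheta Q\vartheta+O_0(\varepsilon^2)$. Moreover $N_0=N_0'+O_{-1/2}(\varepsilon)$, where $N_0'=O_0(\varepsilon)$ and every $2\times2$ block of $N_0'$ is scalar.*

*(b) $N_1\vartheta=O_1(\varepsilon)$ and $(\mathcal DN_1-\Lambda P_1)\vartheta=O_1(\varepsilon^2)$.*

*(c) $N_2=O_{-2}(\varepsilon)$ and $\mathcal DN_2=\chi\Lambda P_1+O_{-2}(\varepsilon^3)$.*

*Proof.* Let $\pi_\pm$ be the spectral projections of $J$, with $J\pi_s=-is\pi_s$. Split the symbol in (8) into pieces $\pi_{s'}b\pi_s$. On each piece, $\mathcal D$ acts as multiplication by $i\Phi$, where
$$\Phi=s'\omega(\xi+p)-s\omega(\xi)-\iota\omega(p).$$
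There is also an error term, which has the same symbol with $h_\iota$ replaced by $(\partial_t+i\iota\Lambda)h_\iota=O(\varepsilon^3)$.

As a function of $|\xi|$, $\omega$ is increasing and $\omega'(0)=1$. It is strictly concave, being the geometric mean of $|\xi|$ and $\tanh|\xi|$. Let $l_1\le l_2\le l_3$ be the lengths of $p,\xi,\xi+p$. Then $l_3\le l_1+l_2$, and $l_2\ge c_0/2$ because $|p|\ge c_0$. Therefore
$$|\Phi|\ge\omega(l_1)+\omega(l_2)-\omega(l_1+l_2)\ge\int_0^{l_1}\big(\omega'(y)-\omega'(y+c_0/2)\big)\,dy .$$
It follows that
$$|\Phi|\gtrsim\min(1,|\xi|,|\xi+p|),\qquad |\varepsilon+i\Phi|\gtrsim\vartheta(\xi)\vartheta(\xi+p). \tag{9}$$

Let $C_1$ be large. In the region $|\xi|\ge C_1\langle p\rangle$ we have $\vartheta(\xi)=\vartheta(\xi+p)=1$. In that region, with bounds polynomial in $\langle p\rangle$:

* if $s\ne s'$, then $(\varepsilon+i\Phi)^{-1}$ has order $-\frac12$;
* if $s=s'$, then $(\varepsilon+i\Phi)^{-1}-(\varepsilon-i\iota\omega(p))^{-1}$ has order $-\frac12$, because $\omega(\xi+p)-\omega(\xi)$ does.

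In the complementary region, any bound by a power of $\langle p\rangle$ gives symbol estimates of every fixed order.

Let $\mathcal R$ denote division of each piece by $\varepsilon+i\Phi$.

(a) Take $N_0=\vartheta(\mathcal RQ)\vartheta$. By (9) it is $O_0(\varepsilon)$, and $\mathcal DN_0=\vartheta Q\vartheta-\varepsilon N_0+O_0(\varepsilon^3)$.

Write each block of the symbol of $Q$ as $b_1I+b_2\operatorname{diag}(1,-1)+b_3$, with $b_3$ off-diagonal and hence of order $-\frac12$. The matrix $\operatorname{diag}(1,-1)$ anticommutes with $J$, so it has only pieces with $s\ne s'$. Modulo order $-\frac12$, the block of $N_0$ therefore has symbol $b_1(\varepsilon-i\iota\omega(p))^{-1}I$.

(b) Take $N_1=\mathcal R(\Lambda P_1)$. Then $N_1\vartheta=(\vartheta^{-1}\Lambda)\,\vartheta(\mathcal RP_1)\vartheta=O_1(\varepsilon)$. The formula for $\mathcal DN_1$ follows as in (a).

(c) Divide the pieces of $\chi\Lambda P_1$ by $i\Phi$. On their support, $|\xi+p|\le c_0/2\le|\xi|\lesssim\langle p\rangle$. So (9) gives $\omega(\xi+p)/|\Phi|\lesssim1$. ∎

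Let $v$ be admissible, and evaluate $B,V,g$ at $v$. Let $\mathcal M$ be $\mathcal M_0$ with $1+V\cdot\nabla B$ replaced by
$$\mathfrak a=1+\partial_tB+V\cdot\nabla B .$$
By Lemma 2,
$$\mathcal G(v)\big(\partial_t-dF(v)\big)=(\partial_t-\mathcal M)\,\mathcal G(v). \tag{10}$$
We do not assume that $v$ solves (1).

**Proposition 4.** *Let $K$ be oscillatory of type $-\frac12$. Let $W$ be a finite family of smooth $\mathbb R^2$-valued functions satisfying*
$$\partial_tW=\mathcal MW+\Lambda KW+f,$$
*where $\mathcal M$ acts on each member of the family. Then there is an energy $\mathcal E(t)\simeq\|W\|_*^2$ such that*
$$|\mathcal E'|\lesssim\varepsilon^2\|W\|_*^2+\|f\|_*\|W\|_* . \tag{11}$$

*Proof.* Put $S=\operatorname{diag}(\mathfrak a,g)$ and $T=J\Lambda S-V\cdot\nabla$. Since $B=\Lambda v_2+O(v^2)$, admissibility gives
$$\mathfrak a-1=\Lambda(Lv)_2+O(\varepsilon^2),\qquad \partial_t\mathfrak a=\Lambda(L^2v)_2+O(\varepsilon^2),\qquad \partial_tg=dg(0)(Lv)_1+O_0(\varepsilon^2).$$
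So $S-1$ and $\partial_tS$ are diagonal, and they are oscillatory modulo $O_0(\varepsilon^2)$.

We write the generator in two ways:
$$\mathcal M+\Lambda K=T+K'=L+\Lambda P .$$
Here $K'=\Lambda K-\operatorname{diag}(\operatorname{div}V,\ [\Lambda,V]\cdot\nabla\Lambda^{-1})$ is oscillatory of type $0$ modulo $O_0(\varepsilon^2)$. Also $P=P_1+O_{1/2}(\varepsilon^2)$, with $P_1$ oscillatory of order $\frac12$.

Call a term *acceptable* if it is bounded by the right side of (11).

**Step 1: the quasilinear energy.** Since $S^*=S$ and $J^*=-J$,
$$\Sigma:=\partial_tS+ST+T^*S=\partial_tS+[V\cdot\nabla,S-1]+(\operatorname{div}V)S .$$
The commutator is $O(\varepsilon^2)$ on $L^2$. Hence
$$\frac d{dt}(SW,W)=((\Sigma+2SK')W,W)+2(Sf,W)=(QW,W)+\text{acceptable}, \tag{12}$$
where $Q$ is oscillatory of type $0$.

**Step 2: the correction.** Let $Y=\vartheta^{-1}W$. We have
$$\vartheta^{-1}\Lambda P\vartheta-\Lambda P=(\vartheta^{-1}-1)\Lambda P\vartheta+\Lambda P(\vartheta-1).$$
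This is $O(\varepsilon)$ on $L^2$, because $(\vartheta^{-1}-1)\omega$ and $\vartheta-1$ are bounded and supported in the unit ball. Thus
$$\partial_tY=TY+f',\qquad\|f'\|\lesssim\varepsilon\|Y\|+\|f\|_* .$$
With $N_0$ from Lemma 3(a),
$$\frac d{dt}(SN_0Y,Y)=\big(S(\mathcal DN_0+[N_0,T-L])Y,Y\big)+(\Sigma N_0Y,Y)+(SN_0f',Y)+(SN_0Y,f').$$
The last three terms are acceptable.

Next, $T-L=J\Lambda(S-1)-V\cdot\nabla$. Its commutator with $N_0$ is $O(\varepsilon^2)$ on $L^2$, for three reasons:

* $V\cdot\nabla$ is scalar and of order one;
* the symbol of $N_0'$ commutes with that of $J\Lambda(S-1)$;
* $N_0-N_0'$ has order $-\frac12$, while $J\Lambda(S-1)$ has order $\frac12$.

Finally $(S(\mathcal DN_0)Y,Y)=(QW,W)+\text{acceptable}$. By (12), the derivative of $(SW,W)-(SN_0Y,Y)$ is acceptable.

**Step 3: the long waves.** Put $\widetilde W=W-N_1W$. By Lemma 3(b),
$$\|\widetilde W-W\|_{H^{-1}}\lesssim\varepsilon\|W\|_* . \tag{13}$$
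Moreover,
$$(\partial_t-L)\widetilde W=\Lambda(P-P_1)W+(\Lambda P_1-\mathcal DN_1)W-(N_1\vartheta)(\vartheta^{-1}\Lambda)PW+f-N_1f,$$
so that
$$\|(\partial_t-L)\widetilde W\|_{H^{-2}}\lesssim\varepsilon^2\|W\|_*+\|f\|_* . \tag{14}$$

Now make the triangular change of variable $W_{\rm lo}=\chi W-N_2\widetilde W$. By Lemma 3(c),
$$(\partial_t-L)W_{\rm lo}=\chi\Lambda(P-P_1)W+\chi\Lambda P_1(W-\widetilde W)+\chi f+O_{-2}(\varepsilon^3)\widetilde W-N_2(\partial_t-L)\widetilde W .$$
In the first two terms, $\chi\Lambda$ absorbs $\vartheta^{-1}$ and any loss of derivatives. By (13) and (14), the last two terms have $L^2$ norm $\lesssim\varepsilon^3\|W\|_*+\varepsilon\|f\|_*$. So (6) gives
$$\|(\partial_t-L)W_{\rm lo}\|_*\lesssim\varepsilon^2\|W\|_*+\|f\|_* .$$
Since $L$ is skew-adjoint and commutes with $\vartheta$, the derivative of $\|W_{\rm lo}\|_*^2$ is acceptable.

**Step 4: coercivity.** Set
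$$\mathcal E=(SW,W)-(SN_0Y,Y)+\|W_{\rm lo}\|_*^2 .$$
The first two terms equal $\|W\|^2+O(\varepsilon)\|W\|_*^2$. Also
$$\|W_{\rm lo}-\chi W\|_*\le\varepsilon^{-1}\|N_2\widetilde W\|\lesssim\|W\|+\varepsilon\|W\|_* .$$
Since $\|W\|_*\simeq\|W\|+\|\chi W\|_*$, we obtain $\mathcal E\simeq\|W\|_*^2$ for small $\varepsilon$. ∎

## 4. Modulated functions

We will solve (1) for a family of data indexed by a phase $\theta\in\mathbb T$. Let $\Gamma$ be the five commuting vector fields
$$\partial_{x_1},\quad\partial_{x_2},\quad\partial_\theta,\quad\varepsilon^{-1}(\partial_{x_1}-k_1\partial_\theta),\quad\varepsilon^{-1}(\partial_{x_2}-k_2\partial_\theta).$$
They commute with Fourier multipliers in $x$. By translation invariance, $\Gamma F(u)=dF(u)\Gamma u$. Define
$$\|z\|_n^2=\sum_{|\alpha|\le n}\int_{\mathbb T}\|\Gamma^\alpha z\|_*^2\,d\theta .$$

**Lemma 5.** *For $r\in\mathbb N$,*
$$\sup_\theta\|z\|_{\mathcal A^r}\lesssim\varepsilon\|z\|_{r+3},\qquad \sup_\theta\|1_{|D|\le c_0}z\|_{\mathcal A^r}\lesssim\varepsilon^2\|z\|_4. \tag{15}$$
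*If $z=f(\varepsilon x,k\cdot x+\theta)$, then*
$$\|z\|_n\lesssim\varepsilon^{-2}\|f^{\rm av}\|_{H^n}+\varepsilon^{-1}\|f\|_{H^{n+1}},\qquad\sup_\theta\|z\|_{\mathcal A^r}\lesssim\|f\|_{H^{r+3}}. \tag{16}$$

*Proof.* On the mode $e^{i\xi\cdot x+ij\theta}$, the fields have symbols $i\xi$, $ij$ and $i\Xi$, where $\Xi=(\xi-jk)/\varepsilon$. We have
$$\sum_j\int\langle j\rangle^{-2}\langle\Xi\rangle^{-4}\,d\xi\lesssim\varepsilon^2.$$
Cauchy–Schwarz gives the first bound in (15), even without the weight $\vartheta^{-1}$. If $|\xi|\le c_0$, then $|\xi|\le|\xi-jk|$ for all $j$. So $\vartheta(\xi)\le\varepsilon\langle\Xi\rangle$, which gives the second bound.

For (16), note that $\|z\|_{L^2(\mathbb R^2\times\mathbb T)}=\varepsilon^{-1}\|f\|_{L^2}$. Use $\vartheta^{-1}\le\varepsilon^{-1}$ for $j=0$, and $\vartheta(\xi)^{-1}\lesssim\langle\Xi\rangle$ for $j\ne0$. ∎

**Lemma 6.** *There is an absolute integer $r_*\ge r_0+3$ with the following property. Suppose that $u$ solves (1) for each $\theta$, that $\|u(t)\|_{l+r_*}\le M_1$, and that $\varepsilon$ is small in terms of $M_1$. Then $u$ is admissible, and $\Gamma^\beta u$ is nearly free for $|\beta|\le l$. The constants depend only on $M_1,l,k$.*

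*Proof.* Put $u^>=1_{|D|>c_0}u$. By (15), $\Gamma^\beta u=O(\varepsilon)$ and $\Gamma^\beta(u-u^>)=O(\varepsilon^2)$ in $\mathcal A^{r_*-3}$.

The quadratic part $F_2$ of $F$ is a sum of bilinear Fourier multipliers in $u,\bar u$ with polynomially bounded symbols. Restrict both input frequencies and the output frequency to $\{|\xi|>c_0\}$, and divide by the corresponding $i\Phi$. By (9), $|\Phi|\gtrsim1$ there. Call the resulting symmetric real-bilinear map $\mathcal B$, and set $u^\flat=u^>-\mathcal B(u,u)$. Then
$$(\partial_t-L)u^\flat=1_{|D|>c_0}\big(F(u)-Lu-F_2(u^>)\big)-2\mathcal B(u,F(u)-Lu).$$
Every term on the right is at least cubic, or is quadratic with a factor $u-u^>$. So the right side and its $\Gamma^\beta$ derivatives are $O(\varepsilon^3)$ in $\mathcal A$, if $r_*$ is large. Thus $\Gamma^\beta u^\flat$ has the required properties.

Finally $\partial_tu=F(u)=Lu+O(\varepsilon^2)$ and $\partial_t^2u=dF(u)F(u)=L^2u+O(\varepsilon^2)$. ∎

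Let $v$ be admissible, uniformly in $\theta$. Define
$$[z]_{n,v}^2=\sum_{|\alpha|\le n}\int_{\mathbb T}\|\mathcal G(v)\Gamma^\alpha z\|_*^2\,d\theta .$$
The map $\mathcal G$ preserves first components, and $\|(\mathcal G-1)z\|_*\lesssim\varepsilon\|z_1\|_{H^1}$. Hence
$$\|z\|_{n-1}\lesssim[z]_{n,v}\lesssim\|z\|_{n+1}. \tag{17}$$

**Proposition 7.** *Suppose that $z$ is smooth and that, for all $|\alpha|\le n$,*
$$\partial_t\Gamma^\alpha z=dF(v)\Gamma^\alpha z+\sum d^{j+1}F(v)(h_1,\dots,h_j,\Gamma^\gamma z)+f_\alpha. \tag{18}$$
*Assume that the sum has a bounded number of terms. In each term, assume that $j\ge1$, that the $h_i$ are nearly free uniformly in $\theta$, and that $|\gamma|\le n-\min(j,2)$. Assume also that, for some $a\ge0$,*
$$\Big(\sum_\alpha\int_{\mathbb T}\|\mathcal G(v)f_\alpha\|_*^2\,d\theta\Big)^{1/2}\lesssim\varepsilon^2\big([z]_{n,v}+a\big).$$
*Then, as long as these hypotheses hold and $t\le T_0/\varepsilon^2$,*
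$$\|z(t)\|_{n-1}\lesssim\|z(0)\|_{n+1}+a .$$

*Proof.* Fix $\theta$. Put $w_\alpha=\mathcal G(v)\Gamma^\alpha z$ and $W=(w_\alpha)_{|\alpha|\le n}$. By (10) and Lemma 2,
$$\partial_tw_\alpha=\mathcal Mw_\alpha+\sum\Lambda H_jw_\gamma+\mathcal Gf_\alpha .$$
Let $e_i$ be the multi-index of $\partial_{x_i}$. Then
$$\partial_{x_i}w_\gamma=w_{\gamma+e_i}-\big(0,\ \Lambda(\partial_{x_i}B\ \Gamma^\gamma z_1)\big),\qquad\|\Gamma^\gamma z_1\|_{H^{n-|\gamma|}}\lesssim\|W\|. \tag{19}$$

If $|\gamma|\le n-2$, two applications of (19) give $\|w_\gamma\|_{H^2}\lesssim\|W\|$. So the terms with $j\ge2$ have $*$-norm $\lesssim\varepsilon^2\|W\|$.

If $|\gamma|\le n-1$, then (19) gives $\|w_\gamma\|_{H^1}\lesssim\|W\|$ and
$$w_\gamma=(1-\Delta)^{-1}\Big(w_\gamma-\sum_i\partial_{x_i}w_{\gamma+e_i}\Big)+O_{H^1}(\varepsilon\|W\|).$$
The main term is a row of scalar multipliers of order $-1$ applied to $W$. Also $H_1(v;h)=H_1(0;h^\flat)+O_{1/2}(\varepsilon^2)$, and $H_1(0;h^\flat)$ is oscillatory of type $\frac12$.

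The terms with $j=1$ therefore add up to $\Lambda KW$, with $K$ oscillatory of type $-\frac12$. By (6), the error has $*$-norm $\lesssim\varepsilon^2\|W\|$.

Apply Proposition 4 and integrate in $\theta$. Gronwall's lemma and (17) finish the proof. ∎

## 5. The approximate solution

Put $\Theta=k\cdot x-\omega_0t+\theta$. Let $u_{\rm in}(x,\theta)$ be the datum (3) with $k\cdot x$ replaced by $k\cdot x+\theta$. Assume $\delta\le1$.

**Lemma 8.** *Let $l\in\mathbb N$, and let $s'$ be large in terms of $l$ and $s$. There is a smooth $U$ on $[0,T_0/\varepsilon^2]$ such that*
$$\|U\|_l\lesssim1,\qquad\|\partial_tU-F(U)\|_l\lesssim\varepsilon^3,\qquad\|u_{\rm in}-U(0)\|_l\lesssim\varepsilon+\delta .$$
*The function $U$ is admissible, and $\Gamma^\beta U$ is nearly free for $|\beta|\le l$. At $\theta=0$, estimates (4) and (5) hold with $U$ in place of $u$ and with $\delta=0$.*

*Proof.* In this proof, $O(\varepsilon^j)$ refers to Sobolev norms of profiles in $(X,\Theta)$, uniformly in $\tau\in[0,T_0]$. Each step loses finitely many derivatives, and this determines $s'$.

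On the harmonic $e^{ij\Theta}$, a multiplier $b(D_x)$ acts as $b(jk+\varepsilon D)$. If $b$ is polynomially bounded and smooth near $jk$, it can be Taylor expanded in this sense. On the same harmonic, $\partial_t+i\Lambda$ acts as
$$\varepsilon^2\partial_\tau+i\big(\omega(jk+\varepsilon D)-j\omega_0-\varepsilon c\cdot D\big). \tag{20}$$

Let $G_0=\Lambda^2$. The quadratic and cubic parts of $F$ are $F_m=F_m^\eta+i\Lambda F_m^\psi$, $m=2,3$, where
$$\begin{aligned}
F_2^\eta&=-\operatorname{div}(\eta\nabla\psi)-G_0(\eta G_0\psi),\\
F_2^\psi&=\tfrac12(G_0\psi)^2-\tfrac12|\nabla\psi|^2,\\
F_3^\eta&=\tfrac12G_0(\eta^2\Delta\psi)+\tfrac12\Delta(\eta^2G_0\psi)+G_0(\eta G_0(\eta G_0\psi)),\\
F_3^\psi&=-G_0\psi\,\big(\eta\Delta\psi+G_0(\eta G_0\psi)\big).
\end{aligned}$$

**The phase shift.** Define the real function $\varphi$ and the modified envelope $\tilde A$ by
$$\varphi=-\varepsilon^{-1}\int_0^\tau\ell(\mu_f)\,d\tau',\qquad\tilde A=Ae^{i\varepsilon\varphi}.$$
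Since $\Omega(\Xi)\simeq|\Xi|$, we have $\varepsilon^{-1}\big|\int_0^\tau e^{-i\tau'\Omega(\Xi)/\varepsilon}d\tau'\big|\lesssim(\varepsilon+|\Xi|)^{-1}$. Hence
$$\nabla\varphi=O(1),\qquad\|\varphi\|_{L^\infty}\lesssim\int\frac{|\hat\mu_f(0,\Xi)|}{\varepsilon+|\Xi|}\,d\Xi\lesssim1 . \tag{21}$$
The last inequality holds because $\rho^{\rm av}$ and $|A(0)|^2$ lie in $L^1\cap H^1$. This is the only use of the $L^1$ hypothesis. Without it, Cauchy–Schwarz gives the bound $|\log\varepsilon|^{1/2}$.

We have $|\tilde A|=|A|$ and $\partial_\tau\tilde A=O(1)$. From (2) and $\nabla\varphi=O(1)$,
$$i\partial_\tau\tilde A+\tfrac12\nabla\cdot(\omega''(k)\nabla\tilde A)=\big(\nu|A|^2+\ell(\mu_0+\mu_f)\big)\tilde A+O(\varepsilon). \tag{22}$$

**The ansatz.** Let $\mu=\mu_0+\mu_f+\varepsilon\mu_1$, and set
$$U=\varepsilon\tilde Ae^{i\Theta}+\varepsilon^2\Big(\mu+\sum_{j=\pm2}A_je^{ij\Theta}\Big)+\varepsilon^3\sum_{j=-1,\pm3}A_je^{ij\Theta}.$$
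Expand $F_2(U)+F_3(U)$ by multilinearity. The terms with prefactor $\varepsilon^2$ have harmonics $0,\pm2$. Those with prefactor $\varepsilon^3$ have harmonics $\pm1,\pm3$. The remaining terms are $O(\varepsilon^4)$, and their zero harmonic is $O(\varepsilon^5)$ because of the left factor $\Lambda$.

**Harmonic $0$.** Use the formulas for $F_2$ and $\omega(\varepsilon D)=\varepsilon|D|+O(\varepsilon^3)$. The zero harmonic of $F_2(\tilde Ae^{i\Theta})$ is
$$-\frac{i\varepsilon}{2\omega_0}(k\cdot D+\lambda|D|)|A|^2+\varepsilon^2|D|\,q(\tilde A)+O(\varepsilon^3).$$
Here $q(A)$ is a sum of bounded multipliers applied to $\bar A\,\partial_iA$ and $A\,\partial_i\bar A$. In particular $q(\tilde A)=q(A)+O(\varepsilon)$. By (2), the first term equals $i\varepsilon\Omega\mu_0$. Set
$$\mu_1=(i\Omega)^{-1}\big(|D|q(A)-\partial_\tau\mu_0\big).$$
The conservation law $\partial_\tau|A|^2=-\operatorname{div}\big(\omega''(k)\operatorname{Im}(\bar A\nabla A)\big)$ shows that $\mu_1$ and its $\tau$-derivatives are $O(1)$. Since $(\varepsilon\partial_\tau+i\Omega)\mu_f=0$, (20) shows that the residual at this harmonic is $O(\varepsilon^5)$.

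**Harmonics $-1,\pm2,\pm3$.** By strict concavity, $\omega(jk)-j\omega_0\ne0$ for $j\ne0,1$.

For $j=\pm2$, expand the forcing and invert (20), both up to relative error $O(\varepsilon^2)$. This defines $A_{\pm2}$ as quadratic differential polynomials in $\tilde A$ and its conjugate. In particular $\partial_\tau A_{\pm2}=O(1)$.

For $j=-1,\pm3$, divide the leading forcing by $i(\omega(jk)-j\omega_0)$. This gives $A_j=O(1)$ with $\varepsilon\partial_\tau A_j=O(1)$.

In all these cases the residual is $O(\varepsilon^4)$.

**Harmonic $1$.** To leading order, $\mu$ carries the elevation $\operatorname{Re}\mu$ and the velocity $\nabla|D|^{-1}\operatorname{Im}\mu$. By the formulas for $F_2$, its interaction with the packet contributes
$$-i\varepsilon^3\big(\lambda\operatorname{Re}\mu+k\cdot\nabla|D|^{-1}\operatorname{Im}\mu\big)\tilde A=-i\varepsilon^3\ell(\mu)\tilde A .$$

The other leading terms are a constant times $\varepsilon^3|A|^2\tilde A$. To find the constant, take $\tilde A=1$, which is Stokes' computation. Write
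$$\eta=\varepsilon\cos\Theta+\varepsilon^2\eta_2\cos2\Theta,\qquad\psi=\varepsilon\omega_0^{-1}\sin\Theta+\varepsilon^2\psi_2\sin2\Theta .$$
Put $g_2=\omega(2k)^2=4\kappa\sigma/(1+\sigma^2)$ and $p_0=\kappa^2(1-\sigma^2)/(1+\sigma^2)$. The second harmonic equations are
$$2\omega_0\eta_2-g_2\psi_2=\frac{p_0}{\omega_0},\qquad \eta_2-2\omega_0\psi_2=-\frac{\kappa(1+\sigma^2)}{4\sigma}.$$
Their solution is
$$\eta_2=\frac{\kappa(3-\sigma^2)}{4\sigma^3},\qquad\psi_2=\frac{\kappa(3+\sigma^4)}{8\omega_0\sigma^3}.$$
The coefficient of $\varepsilon^3e^{i\Theta}$ in $F_2+F_3$ is then
$$-i\Big(p_0\psi_2+\frac{\kappa^2(1+\sigma^2)}{4\omega_0}\eta_2+\frac{\omega_0}4(\omega_0^2g_2-\kappa^2)\Big)=-i\nu .$$
By (20) and (22), the residual at this harmonic is $O(\varepsilon^4)$.

**Conclusion.** By (16), $U$ is bounded in all the norms we need, and
$$\|(\partial_t-L)U-F_2(U)-F_3(U)\|_l\lesssim\varepsilon^3.$$
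The rest of $F(U)$ is $\frac16\int_0^1(1-y)^3d^4F(yU)(U,U,U,U)\,dy$. It obeys the same bound, by (7) and (15).

The profile of $u_{\rm in}-U(0)$ is $O(\varepsilon^2+\varepsilon\delta)$, and its mean is $-\varepsilon^3\mu_1(0)$. So (16) gives the bound on the initial error.

Take $U^\flat=1_{|D|>c_0}(\varepsilon\tilde Ae^{i\Theta})$. By (20), $(\partial_t-L)U^\flat=O(\varepsilon^3)$. With (15) and (16), this shows that the $\Gamma^\beta U$ are nearly free. All coefficients in the ansatz remain $O(1)$ under $\varepsilon\partial_\tau$ and $(\varepsilon\partial_\tau)^2$, so $U$ is admissible.

Finally, (21) gives $\tilde A-A=O(\varepsilon)$, which yields (4) for $U$. The cutoff $1_{|\xi|\le c_0}$ is constant near every $jk$. Hence $1_{|D|\le c_0}U=\varepsilon^2(\mu_0+\mu_f)+O(\varepsilon^3)$, which yields (5) for $U$. ∎

## 6. Proof of the Theorem

Choose $n\ge\max(3r_*+3,\ s+4)$, and put $n'=n+r_*+1$. Then
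$$n'/2+r_*\le n-1,\qquad n+r_*=n'-1. \tag{23}$$
Take $U$ from Lemma 8 with $l=n'+1$. Let $u(t,x,\theta)$ be the solutions with data $u_{\rm in}(\cdot,\theta)$, and put $R=u-U$.

Consider an interval $[0,t_*]\subset[0,T_0/\varepsilon^2]$ on which these solutions exist and
$$\|R(t)\|_{n-1}\le1. \tag{24}$$
Such an interval exists when $\varepsilon+\delta$ is small. All constants below are independent of $t_*$, $\varepsilon$ and $\delta\le1$.

**Step 1: a high norm of the exact solution.** By (24), $\|u\|_{n-1}\lesssim1$. By Lemma 6 and (23), $u$ is admissible and $\Gamma^\beta u$ is nearly free for $|\beta|\le n'/2$.

For $1\le|\alpha|\le n'$, apply the chain rule to $\Gamma^\alpha F(u)$. In each term, place a factor with the most derivatives in the last slot. The other factors carry at least one and at most $n'/2$ derivatives. This gives (18) at level $n'$, with $z=v=u$ and $f_\alpha=0$.

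For $\alpha=0$, Taylor's formula gives
$$F(u)=dF(u)u-\tfrac12d^2F(u)(u,u)+\tfrac12\int_0^1y^2\,d^3F(yu)(u,u,u)\,dy .$$
This has the form (18), with $f_0$ the last term. By (7), $\|\mathcal Gf_0\|_*\lesssim\varepsilon^2\|u\|_{H^2}$.

Proposition 7, with $a=0$, yields
$$\|u(t)\|_{n'-1}\lesssim\|u_{\rm in}\|_{n'+1}\lesssim1 . \tag{25}$$

**Step 2: the error.** Let $v=(u+U)/2$. By (23), (25) and Lemmas 6 and 8, $v$ is admissible and $\Gamma^\beta v$ is nearly free for $|\beta|\le n$. Also $\|\Gamma^\beta R\|_{\mathcal A}\lesssim\varepsilon$ for $|\beta|\le n$.

Expanding about the midpoint $v$ leaves no quadratic term in $R$:
$$\partial_tR=dF(v)R+f,$$
$$f=\frac1{16}\int_{-1}^1(1-|y|)^2\,d^3F\big(v+\tfrac y2R\big)(R,R,R)\,dy-\big(\partial_tU-F(U)\big).$$
Applying $\Gamma^\alpha$ with $|\alpha|\le n$ gives (18), with $z=R$ and $f_\alpha=\Gamma^\alpha f$.

Each term of the differentiated integral contains three explicit factors $\Gamma^\beta R$. One of them has $|\beta|\le n/3$. Apply (7) with that factor in $H^2$ and all the others in $\mathcal A$. Since $n/3+2\le n-1$, (17) and Lemma 8 give
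$$[f]_{n,v}\lesssim\varepsilon^2\|R\|_{n-1}+\varepsilon^3\lesssim\varepsilon^2\big([R]_{n,v}+\varepsilon\big).$$
Proposition 7, with $a=\varepsilon$, yields
$$\|R(t)\|_{n-1}\le C(\varepsilon+\delta). \tag{26}$$

**Step 3: continuation.** Choose $\varepsilon_0$ and $\delta_0$ so small that the preceding estimates apply and $C(\varepsilon_0+\delta_0)\le\frac12$. Then (26) improves (24). By (15), $\|u\|_{W^{5,\infty}}\lesssim\varepsilon$, so the solutions can be continued. By continuity, they exist and satisfy (26) on all of $[0,T_0/\varepsilon^2]$.

Now restrict to $\theta=0$. Sobolev's inequality in $\theta$, together with (15) and (26), gives
$$\|R\|_{H^s}+\varepsilon^{-1}\|R\|_{W^{s,\infty}}+\varepsilon^{-2}\|1_{|D|\le c_0}R\|_{L^\infty}\lesssim\varepsilon+\delta .$$
With the last assertion of Lemma 8, this proves (4) and (5). ∎
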